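\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\Mea}{Mea}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GI}{\mathbb{Z}[\mathrm{i}]}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Count}{\textsc{Count}}
\newcommand{\Iso}{\textsc{ParIsolate}}

\begin{document}
\title{Complex Root Isolation in Almost Linear Size\\ and Log-Squared Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the complex roots of a square-free integer polynomial of degree $n$ with $\tau$-bit coefficients can be isolated by a uniform Boolean circuit of depth $O(\log n\cdot\log(n\tau))$ and size $O((n\tau)^{1+\eps})$, for every fixed $\eps>0$. The benchmark problem of root isolation thus has a deterministic parallel algorithm that runs in log-squared time and whose total work is almost linear in the length of the input. The best published bounds are $O(\log^3(n\tau))$ for the parallel time (Neff, 1994) and $\tilde O(n^2\tau)$ for the work (Pan, 2002).

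The main new tool is an explicit formula for the center of a cluster that contains three quarters of the roots of a polynomial. It needs two polynomial products and no assumption on the remaining roots. It replaces the recursive root finding for high derivatives on which balanced splitting has so far relied, and it yields approximate factorization in $O(\log n)$ rounds of polynomial arithmetic. We apply this to local approximations of the input at a bounded number of precisions. The discriminant limits the total degree of the approximations needed at each precision, and a variant of the Kedlaya--Umans method computes them in logarithmic depth.
\end{abstract}

\section{Introduction}

To isolate the roots of a polynomial is to compute disjoint disks, one around each root. Most exact computations with algebraic numbers begin in this way. Algorithms are customarily compared on the \emph{benchmark problem}, in which the input is a square-free integer polynomial of degree $n$ with $\tau$-bit coefficients. Pan's splitting circle method solves it with $\tilde O(n^2\tau)$ bit operations~\cite{EPT,Pan02}, where $\tilde O$ hides logarithmic factors. Becker, Sagraloff, Sharma and Yap~\cite{BSSY} reached $\tilde O(n^3+n^2\tau)$ by subdivision.

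Such bounds are called near-optimal. As is pointed out in~\cite{BSSY}, however, the lower bound behind this term comes from reading inexact coefficients to high precision, and it says nothing about integer input. That input has only about $n\tau$ bits, and $O(n(\tau+\log n))$ bits suffice for the answer.

A second question is how sequential the problem is. Subdivision descends the tree of nested root clusters one level at a time, and this tree can be very deep. Neff~\cite{Neff} showed that parallel time $O(\log^3(n\tau))$ is nevertheless possible with polynomially many processors.

The two goals appear to conflict. To spend less than $n^2\tau$ operations, an algorithm has to discover which few roots need high precision, and such adaptivity usually costs depth. We show that both bounds can be lowered at once.

\subsection{Overview of the Algorithm and Main Results}

All circuits are Boolean and have fan-in two. Each can be written down by a random access machine in time proportional to its stated size bound. Implied constants may depend on $\eps$.

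\begin{theorem*}
Fix $\eps>0$. For all $n\ge2$ and $\tau\ge1$, there is a circuit of
\[
\text{size } O\big((n\tau)^{1+\eps}\big)\qquad\text{and}\qquad\text{depth } O\big(\log n\cdot\log(n\tau)\big)
\]
with the following behavior. Given a square-free $F\in\ZZ[x]$ of degree $n$ with coefficients of absolute value below $2^\tau$, it returns disjoint isolating disks for all complex roots of $F$ and marks those that contain a real root.
\end{theorem*}

The disks have radius less than $2^{-\tau}$. Replacing $\tau$ by $\tau+b$, we therefore obtain $b$ bits of every root with a circuit of size $O((n(\tau+b))^{1+\eps})$. Our second result concerns arbitrary complex coefficients.

\begin{theorem*}
Fix $\eps>0$. For all $b>n\ge2$, there is a circuit of size $O((nb)^{1+\eps})$ and depth $O(\log n\cdot\log b)$ with the following behavior. Given $O(b)$ bits of each coefficient of a monic polynomial $P$ of degree $n$ with roots in the unit disk, it returns $y_1,\dots,y_n$ with $\|P-\prod_i(x-y_i)\|_1\le2^{-b}$.
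\end{theorem*}

The second theorem is proved by repeatedly splitting a polynomial into two factors of comparable degree. The hard case is a tiny cluster that holds most of the roots, because a splitting circle must pass through it and its location is unknown. The mean of the roots does not help, since it is determined by the outermost ones. We use the following device. For monic $P$ of degree $m$, write $P=A(\frac{d}{dx})\,x^m$ with $\deg A\le m$, and let
\[
U=A(t)A(-t)\bmod t^m,\qquad V=A'(t)A(-t)\bmod t^m .
\]
Passing from $P(x)$ to $P(x+c)$ leaves $U$ unchanged and turns $V$ into $V+cU$. We prove that $V$ is small compared with $U$ when the origin lies in the cluster. Hence the quotient $-V_j/U_j$ of two coefficients locates the cluster, for an index $j$ that is easy to find (Theorem~\ref{thm:center}). Each round of splitting then takes logarithmic depth.

Factoring $F$ itself at the worst-case precision $n\tau$ would still cost $n^2\tau$. The discriminant shows, however, that only $O(n\tau/L)$ roots need more than $L\gg\tau$ bits. We cover these roots by disks on which $F$ is approximated by polynomials of total degree about $n\tau/L$. Factoring these polynomials isolates some of the roots and tells us how to cover the others. From one pass to the next, $L$ grows by a small power of $n\tau$, so the number of passes is bounded. The approximations are interpolated from values of $F$. We compute these values at a cost proportional to the size of $F$ plus the number of bits requested, up to a small power of $n\tau$.

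The result falls short of the ideal in two respects. The overhead in the size is $(n\tau)^\eps$ and not polylogarithmic, and the depth exceeds $\log(n\tau)$ by a factor $\log n$. We also make no claim of practicality.

\subsection{Related Work}

Ben-Or, Feig, Kozen and Tiwari~\cite{BFKT} gave a polylogarithmic-time parallel algorithm for polynomials with only real roots, and Neff~\cite{Neff} removed this restriction. For constant degree, Je\v r\'abek~\cite{Jer} obtained threshold circuits of constant depth.

Factorization along circles is due to Sch\"onhage~\cite{Sch}. Neff and Reif~\cite{NR} made the splits balanced. They locate a massive cluster by finding roots of a high derivative, using a theorem of Coppersmith and Neff~\cite{CN}. Pan~\cite{Pan96,Pan02} refined this into the record bound. These algorithms can be run in polylogarithmic parallel time, with work at least of order $n^2\tau$ on the benchmark problem. We keep their divide-and-conquer scheme, including the treatment of a very small massive cluster as a multiple root. Our way of finding the cluster differs in that it makes no recursive call.

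The representation $P=A(\frac{d}{dx})x^m$ is classical. In the language of~\cite{MSS}, $U$ describes the finite free convolution of $P$ with its reflection, and its coefficients are multiples of the leading coefficients of the transvectants of $P$ with itself. We have not seen these objects used to locate clusters. Our counting test is a variant of the Pellet--Graeffe test of~\cite{BSSY}. The use of Graeffe iteration to expand $1/P$ on a circle appears in~\cite{BGM}.

Adaptive bounds for root isolation are given in~\cite{BSSY,MSW}. Moroz~\cite{Moroz} achieves $\tilde O(n(\tau+\log\kappa))$, where $\kappa$ is the largest condition number of a root. This is again $\tilde O(n^2\tau)$ in the worst case. Our cells in Section~\ref{sec:nodes} are a version of his hyperbolic covering. For the narrower problem of finding the integer roots, see Feng and Nir~\cite{FN}.

Our evaluation method rests on that of Kedlaya and Umans~\cite{KU}, of which a numerical version was given in~\cite{GHHKS}. We add a decomposition of long numbers into digits, so that the coefficients of $F$ are never handled at the high precision. The arithmetic circuits follow~\cite{BCH,RT,SR}.

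\subsection{Structure of the Paper and Reading Guide}

Section~\ref{sec:def} fixes the notation and the unit in which we measure circuits. Sections~\ref{sec:eval} and~\ref{sec:split} treat evaluation and factorization, and they can be read independently. The center formula in Section~\ref{sec:center} does not involve circuits at all. Section~\ref{sec:alg} presents the algorithm \Iso\ and proves it correct, and Section~\ref{sec:analysis} bounds its size and depth. The appendix contains the routine circuit constructions.

\section{Definitions and a Condition Bound}\label{sec:def}

\begin{itemize}
\item Logarithms are binary, and $\log^+x=\max(0,\log x)$. The closed disk with center $c$ and radius $r$ is $\Delta(c,r)$. A \emph{$b$-bit number} is an element of $2^{-b}\GI$ of modulus at most $2^b$.
\item For a polynomial or Laurent series $P$, the norm $\|P\|$ is the sum of the moduli of its coefficients. The Mahler measure of $P=a\prod_i(x-z_i)$ is $\Mea(P)=|a|\prod_i\max(1,|z_i|)$. It is multiplicative, and
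\begin{equation}\label{eq:mea}
\Mea(P)\le\max_{|x|=1}|P(x)|\le\|P\|\le2^{\deg P}\Mea(P).
\end{equation}
\item The input $F\in\ZZ[x]$ is square-free of degree $n\ge2$. After increasing $\tau$ by $\lceil\log(n+1)\rceil$, we have $\|F\|\le2^\tau$ and $\tau\ge\log n$. We put $N=n\tau$, so that $\log N\le2\tau$.
\item By \eqref{eq:mea}, all nonzero roots have modulus between $2^{-\tau}$ and $2^\tau$. A root at the origin can therefore be reported separately and divided out, and we assume $F(0)\ne0$. We write $F^*(x)=x^nF(1/x)$.
\end{itemize}

For a root $z$ of $F$, let
\[
\lambda(z)=\log^+\frac{\max(1,|z|)^{n-2}}{|F'(z)|}.
\]
Since $(F^*)'(1/z)=-z^{2-n}F'(z)$, the quotient is unchanged when $(F,z)$ is replaced by $(F^*,1/z)$.

\begin{lemma}\label{lem:budget}
The sum of $\lambda(z)$ over all roots of $F$ is at most $3N$.
\end{lemma}
\begin{proof}
Put $v(z)=|F'(z)|/\max(1,|z|)^{n-2}$. The discriminant is a nonzero integer of modulus $\Mea(F)^{n-2}\prod_zv(z)$, so $\prod_zv(z)\ge2^{-N}$. For $|z|\le1$ we have $v(z)\le n2^\tau\le2^{2\tau}$, and by symmetry this holds for all roots. Hence $\sum_z\log^+(1/v(z))\le N+2n\tau$.
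\end{proof}

\paragraph{Steps.}
Fix $\eta>0$, and let $K$ be the power of two with $N^\eta\le K<2N^\eta$. All degrees and precisions will be at most $N^{O(1)}$, so their logarithms to the base $K$ are $O(1)$. Implied constants may depend on $\eta$, with one exception: \emph{the exponent in $K^{O(1)}$ is always an absolute constant}. We assume that $N$ is large in terms of $\eta$, which excludes only finitely many input sizes. In particular, $K$ exceeds every quantity of the form $(\log N)^{O(1)}$ that we meet.

\begin{definition}
A \emph{step of volume $S$} is a circuit of depth $O(\log N)$ and size $K^{O(1)}S$ that can be constructed in time $K^{O(1)}S$.
\end{definition}

Steps placed side by side form a step, and their volumes add. A sequence of $O(1)$ steps of volume $K^{O(1)}S$ is a step of volume $S$.

\begin{lemma}\label{lem:tools}
For inputs made of $b$-bit numbers, each of the following can be done in a step of volume $mb$:
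\begin{enumerate}[(a)]
\item sorting or adding $m$ numbers, and answering $m$ queries to a table with $m$ entries;
\item a discrete Fourier transform of length $m$, with error at most $2^{-b}$;
\item the exact product of at most $K$ polynomials of degree at most $m$;
\item the exact computation of $P(c+rx)$, for $\deg P\le m\le b$ and $O(b/m)$-bit numbers $c,r$;
\item $m$ divisions of numbers, and the computation of $1/(1-u)$ and $\exp u$ modulo $t^{m+1}$ for a polynomial $u$ with $u(0)=0$ and $\|u\|\le1/8$, all with error at most $2^{-b}$.
\end{enumerate}
\end{lemma}

The proof is in the appendix. We call a number \emph{short} if it has $K^{O(1)}$ bits. By~\cite{BCH}, iterated products and division with remainder of integers have polynomial-time constructible circuits of polynomial size and logarithmic depth. On short numbers these operations, and Chinese remaindering, are therefore steps of volume $1$. Products of Gaussian integers reduce to products of integers by treating $\mathrm i$ as a variable and using Kronecker substitution.

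\section{Evaluating at High Precision}\label{sec:eval}

\begin{theorem}\label{thm:eval}
Let $b\ge\tau$. Given $F$ and $M$ points, each a $b$-bit number $x$ with $|x|^n\le2^b$, all values $F(x)$ can be computed with error at most $2^{-b}$ in a step of volume $n\tau+Mb$.
\end{theorem}

\begin{proof}
\emph{Lowering the degree.} Let $u=\lceil\log_K(n+1)\rceil=O(1)$, so that $K^u\le Kn$. Writing the exponents in base $K$ gives a polynomial $G$ with partial degrees below $K$ and
\[
F(x)=G\big(x,x^K,\dots,x^{K^{u-1}}\big).
\]
For each point $x$, we take $K$-th powers $u-1$ times and round to $O(b)$ bits each time. A powering loses $O(b)$ bits of accuracy. We thus obtain $O(b)$-bit numbers $\xi_0,\dots,\xi_{u-1}$ with $|G(\xi)-F(x)|\le2^{-b-1}$. We will compute $G(\xi)$ exactly.

\emph{Shortening the numbers.} Cut the binary expansion of $\xi_j$ into blocks of $\tau$ bits. This gives $\xi_j=X_j(2,2^\tau)$ for a Laurent polynomial $X_j(v,w)$ whose coefficients have real and imaginary parts in $\{0,\pm1\}$. Its exponents lie in $[0,\tau)$ for $v$ and are $O(b/\tau)$ in modulus for $w$. Likewise, replace every coefficient of $G$ by the polynomial in $v$ formed from its signed bits, and call the result $\hat G(v;\cdot)$. Then
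\[
H(v,w)=\hat G\big(v;X_0(v,w),\dots,X_{u-1}(v,w)\big)\quad\text{satisfies}\quad H(2,2^\tau)=G(\xi).
\]
The exponents of $H$ lie in a box of size $O(K\tau)\times O(Kb/\tau)$, and its coefficients are Gaussian integers with $O(K\log N)$ bits. In the sum $H(2,2^\tau)$, each bit position is touched by $K^{O(1)}$ coefficients. So $G(\xi)$ is obtained from $H$ by adding $K^{O(1)}$ long numbers.

By an inverse Fourier transform and rounding, we can recover $H$ from its values, with error at most $1/4$, on a grid of $O(K\tau)\times O(Kb/\tau)$ pairs $(\zeta,\omega)$ of roots of unity. For these values it suffices to know the coefficients of $\hat G(\zeta;\cdot)$ and the numbers $X_j(\zeta,\omega)$ to $K^2$ binary places. Fourier transforms provide them in a step of volume $n\tau+Mb$.

What remains is the following task for each of the $O(K\tau)$ values of $\zeta$: evaluate one polynomial with partial degrees below $K$ at $O(KMb/\tau)$ points. After clearing denominators, its coefficients, the points and the values consist of Gaussian integers with $O(K^3)$ bits.

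\emph{Table look-up.} We now follow~\cite{KU}. The values are determined by their residues modulo the primes $p\equiv1\pmod 4$ below $K^4$, and for such a prime $\GI/(p)\cong\FF_p\times\FF_p$. In each copy of $\FF_p$, lift the coefficients and the points to $\{0,\dots,p-1\}$. The values of the lifted polynomial are integers with $O(K\log K)$ bits. They are determined by their residues modulo the primes $p'$ up to a bound $O(K\log K)$.

For each $p'$, tabulate the polynomial on all of $\FF_{p'}^u$, substituting one variable at a time. Each intermediate table has at most $\max(K,p')^u\le K^u(\log N)^{O(1)}\le K^2n$ entries, and each entry is a sum of $K$ short products. Look up the required values by Lemma~\ref{lem:tools}(a), and apply Chinese remaindering twice. For one $\zeta$ this is a step of volume $n+Mb/\tau$. Summing over $\zeta$ proves the claim.
\end{proof}

Square-freeness was not used, so the theorem also applies to $F'$, with $2\tau$ in place of $\tau$.

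\section{Splitting a Polynomial}\label{sec:split}

Only two results of this section are needed later:
\begin{itemize}
\item the factor that belongs to the roots in a disk can be computed in one step, if the radius may be adjusted by a factor of at most two (Lemma~\ref{lem:split});
\item a polynomial of degree $m$ can be factored approximately in $O(\log m)$ steps (Theorem~\ref{thm:factor}).
\end{itemize}
Here $N$ is merely a parameter with $m,b\le N^{O(1)}$. Unless stated otherwise, $P\ne0$ has degree at most $m$ and $b$-bit coefficients, where $b\ge m\log N$. If only $b\ge m$ is known, we first multiply $b$ by $K$. Centers and radii are $O(b/m)$-bit numbers. We write $\nu(c,r)$ for the number of roots of $P$ in $\Delta(c,r)$, counted with multiplicity.

\subsection{Counting and Splitting by Graeffe Iteration}

Define the Graeffe iterates of order $K$ by
\[
P_0=\theta_0P,\qquad P_{j+1}(x^K)=\theta_{j+1}\prod_{\omega^K=1}P_j(\omega x),
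\]
where the $\theta_j$ are powers of two chosen so that $1/4\le\|P_j\|\le4$. The roots of $P_j$ are the $K^j$-th powers of the roots of $P$.

\begin{lemma}\label{lem:graeffe}
Let $s=O(1)$ and $0<\gamma<1$.
\begin{enumerate}[(a)]
\item We have $|\log\theta_j|=O(Km)$ for $j\ge1$. The polynomials $P_0,\dots,P_s$ can be computed with error at most $2^{-b}$ in a step of volume $mb$.
\item The coefficients of $P_s$ whose index is outside $[\nu(0,1-\gamma),\nu(0,1+\gamma)]$ have total modulus at most $2^{m-\gamma K^s}\|P_s\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By \eqref{eq:mea}, the norm of $\prod_\omega P_j(\omega x)$ lies between $\Mea(P_j)^K\ge2^{-(m+2)K}$ and $4^K$. So one iteration multiplies an error by at most $2^{O(Km)}$, and a working precision of $b+O(Km)$ bits is enough. Each iteration is a step by Lemma~\ref{lem:tools}(c).

(b) Expand $P_s$ as a sum of at most $2^m$ terms, one for each subset of its roots. A term of index below $\nu(0,1-\gamma)$ contains a root of modulus at most $2^{-\gamma K^s}$. A term of index above $\nu(0,1+\gamma)$ omits a root of modulus at least $2^{\gamma K^s}$. In both cases the term has modulus at most $2^{-\gamma K^s}\Mea(P_s)$.
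\end{proof}

\begin{corollary}
If $r_2/r_1\ge1+N^{-O(1)}$, a step of volume $mb$ computes an integer $\Count(c,r_1,r_2)$ that lies between $\nu(c,r_1)$ and $\nu(c,r_2)$.
\end{corollary}
\begin{proof}
Write $r_1=(1-\gamma)r$ and $r_2=(1+\gamma)r$. Apply Lemma~\ref{lem:graeffe} to $P(c+rx)$ with $\gamma K^s\ge8m$, and return the index of the largest computed coefficient of $P_s$. Some coefficient has modulus at least $\|P_s\|/(m+1)$, so this index is in the required range.
\end{proof}

\begin{lemma}\label{lem:split}
Given $c$ and $r$, a step of volume $mb$ computes a radius $r'\in[r,2r]$ and, with error at most $2^{-b}$, the monic polynomial $W$ whose roots are the roots of $P$ in $\Delta(c,r')$.
\end{lemma}
\begin{proof}
We first find an annulus without roots. Suppose that an interval $I$, initially $(r,2r]$, contains $e$ of the distances from $c$ to the roots. Divide it into $4K$ equal parts with endpoints $a_0<a_1<\cdots$, and compute $k_i=\Count(c,a_{2i},a_{2i+1})$ for $0\le i\le K$. The part $(a_{2i+1},a_{2i+2}]$ contains at most $k_{i+1}-k_i$ distances, and these $K$ differences sum to at most $e$. We replace $I$ by the part with the smallest difference, which contains at most $e/K$ distances. After $O(1)$ repetitions, $I$ contains none.

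Let $r'$ be the midpoint of $I$. Then $Q(x)=P(c+r'x)$ has no root with $1-\gamma<|x|\le1+\gamma$, where $\gamma=N^{-O(1)}$. Let $z_1,\dots,z_k$ be its roots in the unit disk, and let $Q_0,\dots,Q_s$ be its Graeffe iterates, with $s=O(1)$ and $\gamma K^s\ge K^2b$. We work with $K^2b$ bits.

By Lemma~\ref{lem:graeffe}(b), $Q_s$ differs from a monomial $ax^k$ by at most $2^{m+2-K^2b}$. So the Laurent series of $1/Q_s$ on the unit circle is $a^{-1}x^{-k}$, up to an error of the same order. We descend with the identity
\[
\frac1{Q_j(x)}=\frac{C_j(x)}{Q_{j+1}(x^K)},\qquad C_j(x)=\theta_{j+1}\prod_{\omega^K=1,\ \omega\ne1}Q_j(\omega x).
\]
Since $\deg C_j\le(K-1)m$, the coefficients of $1/Q_j$ with index in $[-2m,2m]$ depend only on the coefficients of $1/Q_{j+1}$ in the same range. The $C_j$, and therefore the series $1/Q_j$, have norm $2^{O(Km)}$. Thus the descent loses only $O(Km)$ bits.

One more product gives the power sums $\sigma_l=\sum_{i\le k}z_i^l$ for $0\le l\le m$, because $\sigma_l$ is the coefficient of $x^{-l-1}$ in $Q_0'/Q_0$. Finally,
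\[
\prod_{i\le k}(1-z_it)\equiv\exp\Big(-\sum_{l=1}^m\sigma_lt^l/l\Big)\pmod{t^{m+1}}.
\]
Lemma~\ref{lem:tools}(e) applies once $t$ is divided by a power of two between $16m$ and $32m$. Undoing this scaling, reversing the coefficients and returning to the original variable gives $W$, at a further loss of $O(b)$ bits.
\end{proof}

\subsection{The Center of a Massive Cluster}\label{sec:center}

Let $P=\sum_{j=0}^mp_jx^{m-j}$ be any monic complex polynomial of degree $m\ge2$. Put
\[
A(t)=\sum_{j=0}^m\frac{(m-j)!}{m!}\,p_jt^j,
\]
and let $U=\sum_{j<m}U_jt^j$ and $V=\sum_{j<m}V_jt^j$ be the truncations of $A(t)A(-t)$ and $A'(t)A(-t)$. Note that $U_0=1$. Let $\Lambda=(2m)^{12}$.

\begin{theorem}\label{thm:center}
Suppose that $\Delta(c^*,\rho)$ contains at least $3m/4$ roots of $P$. Let $\sigma>0$ satisfy $\sigma\ge\Lambda\rho$, and let $j$ maximize $|U_j|\sigma^{-j}$. Then
\[
\Big|c^*+\frac{V_j}{U_j}\Big|\le2m^2\sigma.
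\]
\end{theorem}
\begin{proof}
We have $P=A(\frac d{dx})x^m$. By Taylor's formula, replacing $P(x)$ by $P(x+c)$ replaces $A$ by $e^{ct}A \bmod t^{m+1}$. This leaves $U$ fixed and replaces $V$ by $V+cU$. Replacing $P(x)$ by $\sigma^{-m}P(\sigma x)$ divides $U_l$ by $\sigma^l$ and $V_l$ by $\sigma^{l+1}$. So we may assume $c^*=0$ and $\sigma=1$, and we must show $|V_j|\le2m^2|U_j|$.

We first show that the truncation loses little. A product of $l\ge m/2$ of the $m$ roots has at least $m/4$ factors of modulus at most $1/\Lambda$. Hence $|p_l|\le\binom ml\Lambda^{-m/4}\Mea(P)$. Moreover $\Mea(P)\le\|P\|\le m^m\|A\|$. So the terms of $A$ of degree at least $m/2$ have norm at most
\[
(2m)^m\Lambda^{-m/4}\|A\|\le16^{-m}\|A\|.
\]
Let $Q(t)=A(t)A(-t)$, without truncation. Every contribution to $Q-U$ involves one of these terms, so $\|Q-U\|\le2\cdot16^{-m}\|A\|^2$. On the other hand, \eqref{eq:mea} gives $\|Q\|\ge\Mea(A)^2\ge4^{-m}\|A\|^2$. It follows that
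\[
\|Q\|\le2\|U\|\le2m|U_j|.
\]

Next, $A'(t)A(-t)=\sum_\alpha Q(t)/(t-\alpha)$, where $\alpha$ runs over the at most $m$ roots of $A$, with multiplicity. Since $Q(\alpha)=0$, the coefficient of $t^j$ in $Q(t)/(t-\alpha)$ is
\[
\sum_{l>j}Q_l\alpha^{l-j-1}=-\sum_{l\le j}Q_l\alpha^{l-j-1}.
\]
Its modulus is at most $\|Q\|$, by the left side if $|\alpha|\le1$ and by the right side otherwise. Therefore $|V_j|\le m\|Q\|\le2m^2|U_j|$.
\end{proof}

The theorem does not require the cluster to be separated from the other roots, which may approach it at arbitrarily many scales.

\subsection{Balanced Splitting and Factorization}

\begin{lemma}\label{lem:round}
Let $P$ be monic of degree $m\ge2$ with all roots in $\Delta(0,2)$. A step of volume $mb$ computes monic polynomials $P_1,P_2$ with $b$-bit coefficients such that $\|P-P_1P_2\|\le2^{O(m)-b}$. Their degrees sum to $m$, and both are at most $(1-2^{-12})m$.
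\end{lemma}
\begin{proof}
Let $\mu=\lceil3m/4\rceil$, and let $\rho\le2$ be the least radius of a disk containing $\mu$ roots. We compute $(m!)^2U$ and $(m!)^2V$ exactly.

For an integer $e$, put $\sigma=2^{-e}$, choose $j$ as in Theorem~\ref{thm:center}, and compute a point $c_e\in\sigma\GI$ within $\sigma$ of $-V_j/U_j$. Call $e$ \emph{good} if
\[
|c_e|\le4+3m^2\sigma\qquad\text{and}\qquad\Count(c_e,4m^2\sigma,8m^2\sigma)\ge\mu.
\]
By Theorem~\ref{thm:center}, every $e$ with $2^{-e}\ge\Lambda\rho$ is good. In particular, $e_0=-\lceil\log(2\Lambda)\rceil$ is good. Let $e_1=O(b/m)$ be so large that $\delta=8m^22^{-e_1}$ satisfies $40^m\delta^{m/4}\le2^{-b}$. Testing any $e$ between $e_0$ and $e_1$ is a step.

\emph{Case 1: $e_1$ is good.} Put $c=c_{e_1}$ and $k=\lfloor m/2\rfloor$. Then $\mu$ roots lie within $\delta$ of $c$, all roots lie within $5$ of $c$, and $|c|\le3$. The terms of $P(c+x)$ of degree below $k$ therefore have norm at most $10^m\delta^{m/4}$. We delete them and shift back. This gives $P_1=(x-c)^k$ and a cofactor $P_2$ with $\|P-P_1P_2\|\le40^m\delta^{m/4}\le2^{-b}$.

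\emph{Case 2: $e_1$ is not good.} A $K$-ary search, with $O(1)$ rounds, finds a good $e$ such that $e+1$ is not good. Then $2^{-e-1}<\Lambda\rho$. So we know a disk $\Delta_0=\Delta(c_0,r_0)$ that contains $\mu$ roots and has radius $r_0\le N^{O(1)}\rho$.

For each $r\in\{r_0,r_0/2,\dots,r_0/K\}$ and each $c\in c_0+r\GI$ with $|c-c_0|\le2r_0$, compute
\[
k^-=\Count(c,r,3r),\qquad k^+=\Count(c,6r,8r).
\]
Call $(c,r)$ \emph{balanced} if $k^-\ge2^{-12}m$ and $k^+<\mu$.

Suppose that no pair is balanced. We claim that for each of these $r$, some $c$ has $k^+\ge\mu$. By induction from the largest radius, we may assume that some disk of radius $16r$ contains $\mu$ roots. At least $m/2$ of them lie in $\Delta_0$, and these are covered by at most $35^2$ of the tested disks $\Delta(c,r)$. One of these disks has $k^-\ge2^{-12}m$, and hence $k^+\ge\mu$. Then $\Delta(c,8r)$ contains $\mu$ roots, which continues the induction.

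In this situation we replace $\Delta_0$ by a disk of radius $8r_0/K$ that contains $\mu$ roots, and we repeat. The radius cannot fall below $\rho$, so a balanced pair $(c,r)$ appears after $O(1)$ repetitions. Lemma~\ref{lem:split}, applied with radius $3r$, now yields a factor $P_1$ whose degree lies between $k^-$ and $k^+$. The cofactor $P_2$ is found by dividing the reversed polynomials as power series. For this we use Lemma~\ref{lem:tools}(e), after scaling the variable by a power of two of order $m$.

In both cases the factors have norm $2^{O(m)}$. Rounding them to $b$ binary places gives the stated error.
\end{proof}

\begin{theorem}\label{thm:factor}
Let $P$ be a monic complex polynomial of degree $m\ge2$ with roots in the unit disk, and let $b>m$. From a monic approximation of $P$ with error at most $2^{-b-1}$, a sequence of $O(\log m)$ steps of volume $mb$ computes $y_1,\dots,y_m\in\Delta(0,2)$ with $\|P-\prod_i(x-y_i)\|\le2^{-b}$.
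\end{theorem}
\begin{proof}
In each round, apply Lemma~\ref{lem:round} with precision $Kb$ to all current factors of degree at least two. After $O(\log m)$ rounds, all factors are linear.

For $|x|\ge2$ we have $|P(x)|\ge(|x|/2)^m>2^{-b}|x|^m$. So, as long as the product of the factors is within $2^{-b}$ of $P$, all their roots lie in $\Delta(0,2)$, and any product of some of them has norm at most $3^m$. Replacing one factor by two then changes the whole product by at most $2^{O(m)-Kb}$. There are $m-1$ replacements, so the product stays within $2^{-b}$ of $P$ throughout.

The degrees of the factors depend on the input. For each power of two $d\le m$, a round therefore provides $\lfloor m/d\rfloor$ copies of the circuit for degrees in $[d,2d)$, and the factors are routed to them by sorting. Treating the exact degree as an input only requires shifting arrays of coefficients by a variable offset.
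\end{proof}

With $N=mb$ and $\eta$ a small multiple of $\eps$, this proves the second theorem of the introduction.

\section{\Iso: The Isolation Algorithm}\label{sec:alg}

We first describe how to approximate the roots of $F$ in the closed unit disk. The other roots are found by running the same procedure on $F^*$.

\subsection{Cells and Nodes}\label{sec:nodes}

The algorithm passes through the \emph{levels} $L=K\tau,K^2\tau,\dots$ and stops after the first level with $L\ge N$. There are $O(1)$ levels. At level $L$ we work with the precision
\[
B=K^2L
\]
inside the disk $D_L=\Delta(0,1+\min(1,L/n))$. On this disk, $|x|^n\le2^{2L}$ and $|F(x)|\le2^{3L}$. Let $w_L(x)$ be the distance from $x\in D_L$ to the boundary of $D_L$.

\begin{definition}
A \emph{node} of level $L$ is a disk $\Delta(c,r)$, with $O(L)$-bit numbers $c,r$ and $2^{-L}\le r\le1$, together with an integer $R\in[5,L]$ such that $\Delta(c,2^Rr)\subseteq D_L$. Its \emph{weight} is $\min(n,L/R)$. The node is \emph{flat} if $|F|\le2^{-L}$ on $\Delta(c,r)$.

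An \emph{$L$-cell} is a node with $R=5$ such that $r$ is a power of two, $c\in\frac r2\GI$, $|c|\le1$, and $32r\le w_L(c)\le256r$.
\end{definition}

\begin{lemma}\label{lem:cells}
\begin{enumerate}[(a)]
\item There are $O(1+n/L)$ $L$-cells, and they cover the closed unit disk. Each point lies in $O(1)$ of the enlarged cells $\Delta(c,3r)$. Each $L$-cell meets $O(1)$ $KL$-cells.
\item The number of flat $L$-cells is $O(N/L^2)$, and it is zero if $L\ge n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Cells of radius $r$ lie within distance $O(r)$ of the unit circle, so there are $O(1/r)$ of them. The count follows because $r\ge\min(1,L/n)/256$. Given $|z|\le1$, choose the power of two $r$ in $(w_L(z)/128,w_L(z)/64]$, and round both coordinates of $z$ towards zero to multiples of $r/2$. This gives the center of a cell that contains $z$.

If $x$ lies in an enlarged cell, then $r=\Theta(w_L(x))$, which leaves $O(1)$ possibilities. Similarly, a $KL$-cell that meets the $L$-cell $\Delta(c,r)$ has radius $\Theta(w_{KL}(c))=\Omega(r)$, and there are $O(1)$ such cells.

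(b) On any circle $|x|=t\le1$, the function $\log|F|$ is at most $\tau$. By Jensen's formula, its mean is at least $\log|F(0)|\ge0$. So $|F|\le2^{-L}$ on at most a fraction $\tau/L$ of the circle. Every cell has a constant fraction of its area inside the unit disk. Comparing areas, we find $O(\tau/(Lr))$ flat cells of radius $r$, and $O((\tau/L)(1+n/L))$ flat cells in all. For $L<n$ this is $O(N/L^2)$. For $L\ge n$ it is $O(1/K)$, which is less than one.
\end{proof}

For a node, put $g(x)=F(c+rx)$, and let $q$ be the least power of two exceeding $\min(n,10B/R)$. By Cauchy's estimate, the $l$-th coefficient of $g(16x)$ has modulus at most $2^{3L-l(R-4)}$, and $R-4\ge R/5$. So the polynomial interpolating $g$ at $q$ equally spaced points of the circle $|x|=16$ differs from $g$ by at most $2^{3L+2-2B}$ on $\Delta(0,16)$. From $q$ values of $F$, each to $O(B)$ bits, one Fourier transform therefore gives a polynomial $T$ with $O(B)$-bit coefficients such that
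\begin{equation}\label{eq:model}
\deg T<q,\qquad|T-g|\le2^{-B}\ \text{ on }\Delta(0,16).
\end{equation}
We call $T$ the \emph{model} of the node. The node is \emph{live} if some coefficient of $T$ has modulus at least $2^{-2L}$. A node that is not live is flat, since $q2^{-2L}+2^{-B}\le2^{-L}$.

\begin{lemma}\label{lem:unit}
Let $T$ be the model of a live node. Let $W$ be the monic polynomial whose roots are the roots of $T$ in $\Delta(0,r')$, where $3\le r'\le6$, and let $E=T/W$. Then $k=\deg W\le12L$, and $2^{-O(L)}\le|E|\le2^{4L}$ on $\Delta(0,5/2)$.
\end{lemma}
\begin{proof}
On $|x|=16$ we have $|T|\le2^{4L}$ and $|W|\ge10^k$. So $|E|\le2^{4L}10^{-k}$ on $\Delta(0,16)$. As the node is live, some $x_0$ in the unit disk satisfies $2^{-2L}\le|T(x_0)|\le7^k|E(x_0)|$. This gives $(10/7)^k\le2^{6L}$, hence $k\le12L$ and $|E(x_0)|\ge2^{-O(L)}$. The function $4L-\log|E|$ is harmonic and nonnegative on $|x|<3$. Harnack's inequality now gives the lower bound.
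\end{proof}

\subsection{The Algorithm}

Let $\ell=\lceil\log N\rceil^2$. The nodes of the first level are all its cells. At each level $L$, all nodes are processed in parallel as follows.

\medskip\noindent
\fbox{\parbox{0.96\textwidth}{
\textbf{Processing a node $\Delta(c,r)$ of level $L$ in \Iso.}
\begin{enumerate}
\item Compute the model $T$.
\item If the node is not live, stop. If it is a cell, first pass all $KL$-cells that meet it to the next level. A cell passed on several times is kept once.
\item Apply Lemma~\ref{lem:split} to $T$, with center $0$ and radius $3$, to approximate $W$. Apply Theorem~\ref{thm:factor} to $8^{-k}W(8x)$ with precision $2B$; for $k\le1$ there is nothing to factor. Scaling back gives $\tilde W=\prod_{i\le k}(x-y_i)$ with $|y_i|\le16$.
\item Record the points $c+ry_i$ as \emph{candidates} of level $L$.
\item For each power of two $d$ with $2\le d\le k$, put $R_d=\lfloor KL/(d\ell)\rfloor$. For each $a\in2^{-R_d}\GI$ such that $|a|\le3/2$ and $\Delta(a,2^{1-R_d})$ contains at least $d$ of the $y_i$, pass the \emph{child} $\Delta(c+ra,2^{-R_d}r)$, with $R=R_d$, to the next level.
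\end{enumerate}}}
\medskip

The $y_i$ are counted with multiplicity. Since $d\le12L$, we have $5\le R_d\le KL/2$. Also $\Delta(c+ra,r)\subseteq D_L$. So every child is a node of level $KL$.

For a live node, put $h=E\tilde W$, with $E$ as in Lemma~\ref{lem:unit}. Since $\|W-\tilde W\|\le8^k2^{-2B}$, inequality \eqref{eq:model} and Cauchy's estimate give
\begin{equation}\label{eq:close}
|g-h|\le2^{1-B}\ \text{ on }\Delta(0,5/2),\qquad|g'-h'|\le2^{3-B}\ \text{ on }\Delta(0,9/4).
\end{equation}
The zeros of $h$ in $\Delta(0,5/2)$ are exactly the $y_i$ in this disk. The next two lemmas show that every root in a live node is either approximated well or passed on.

\begin{lemma}\label{lem:simple}
Let $\zeta\in\Delta(0,2)$ be a zero of $g$ with $|g'(\zeta)|\ge2^{-B/4}$. Then some $y_i$ satisfies $|y_i-\zeta|\le2^{-B/2}$ and $|h'(y_i)|\ge|g'(\zeta)|/2$. No other zero of $g$ lies within $2^{1-B/2}$ of $\zeta$.
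\end{lemma}
\begin{proof}
Cauchy's estimate gives $|g''|\le2^{3L}$ on $\Delta(0,3)$. So $|g'-g'(\zeta)|\le|g'(\zeta)|/4$ on $\Delta(\zeta,2^{1-B/2})$, and $g$ is injective there. On the circle of radius $2^{-B/2}$ around $\zeta$ we get $|g|\ge\frac34\,2^{-3B/4}$. The claims follow from \eqref{eq:close} and Rouch\'e's theorem.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $\zeta\in\Delta(0,1)$ be a zero of $g$ with $|g'(\zeta)|<2^{-B/4}$. Then the root $c+r\zeta$ lies in a child that is not flat.
\end{lemma}
\begin{proof}
By \eqref{eq:close} and Lemma~\ref{lem:unit}, the polynomial $\tilde W=h/E$ satisfies
\begin{equation}\label{eq:small}
|\tilde W(\zeta)|\le2^{-B/5},\qquad|\tilde W'(\zeta)|\le2^{-B/5}.
\end{equation}
In particular $k\ge2$. Let $\delta_1\le\dots\le\delta_k$ be the distances from $\zeta$ to the $y_i$. Call a power of two $d\in[2,k]$ \emph{full} if $\delta_d\le2^{-R_d}$. If $d$ is not full, then
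\begin{equation}\label{eq:block}
\prod_{d\le i<2d,\ i\le k}\delta_i\ \ge\ 2^{-dR_d}\ \ge\ 2^{-KL/\ell}.
\end{equation}
There are $O(\log N)$ values of $d$. If none of them were full, the product $\Pi=\delta_2\cdots\delta_k$ and the distance $\delta_2$ would both be at least $2^{-KL}$. The first inequality in \eqref{eq:small} would give $\delta_1\le2^{KL-B/5}\le\delta_2/(2k)$. Then $|\tilde W'(\zeta)|\ge\Pi/2$, contradicting the second inequality.

Let $d$ be the largest full value, put $\varrho=2^{-R_d}$, and let $a$ be a point of $\varrho\GI$ nearest to $\zeta$. Then $|a-\zeta|\le\varrho$, and $\Delta(a,2\varrho)$ contains $d$ of the $y_i$. So $a$ defines a child, and this child contains the root. Applying \eqref{eq:mea} to $\tilde W(a+\varrho x)$, we get
\[
\max_{\Delta(a,\varrho)}|\tilde W|\ \ge\ \prod_i\max(\varrho,|a-y_i|)\ \ge\ 2^{-k}\prod_i\max(\varrho,\delta_i).
\]
The indices $i<2d$ contribute at least $\varrho^{2d}\ge2^{-2KL/\ell}$ to the last product. The other indices are covered by \eqref{eq:block}. So the maximum is at least $2^{-KL/2}$. By Lemma~\ref{lem:unit} and \eqref{eq:close}, $|g|$ exceeds $2^{-KL}$ somewhere on $\Delta(a,\varrho)$.
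\end{proof}

\begin{theorem}\label{thm:complete}
For every root $z$ of $F$ with $|z|\le1$, there is a level at which $|F'(z)|\ge2^{-B/4}$ and some candidate lies within $2^{-B/2}$ of $z$.
\end{theorem}
\begin{proof}
Suppose that $z=c+r\zeta$ lies in a node of level $L$ that is a cell or is not flat. This holds at the first level. If the node is not live, it is flat and hence a cell, and $z$ lies in one of the $KL$-cells passed on. If it is live and $|g'(\zeta)|<2^{-B/4}$, then $z$ lies in a child that is not flat, by Lemma~\ref{lem:cover}. In both cases the supposition holds at the next level. In the remaining case, Lemma~\ref{lem:simple} proves the claim, since $r\le1$.

At the last level we have $L\ge N\ge n$. So every cell is live, by Lemma~\ref{lem:cells}(b). Moreover $|g'(\zeta)|\ge2^{-L-3N}\ge2^{-B/4}$, by Lemma~\ref{lem:budget}. Hence only the remaining case can occur there.
\end{proof}

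\subsection{From Candidates to Isolating Disks}\label{sec:cert}

For each candidate $x$ of level $L$ with $|x|\le1+1/n$, compute approximations $f_0$ of $F(x)$ and $f_1$ of $F'(x)$, with error at most $2^{-B}$. Let $l\ge0$ be the least integer with $|f_1|\ge2^{-l}$, if there is one. We \emph{accept} the pair $(x,l)$ if
\[
l\le B/3\qquad\text{and}\qquad|f_0|\le2^{-2l-K\tau}.
\]
Below we use that $|F''|\le2^{6\tau}$ on $\Delta(0,1+2/n)$.

The candidate provided by Theorem~\ref{thm:complete} is accepted. Indeed, it has $l\le B/4+1$ and $|F'(z)|\le2^{2\tau+2-l}$, and therefore $|f_0|\le2^{2\tau+4-l-B/2}\le2^{-2l-K\tau}$.

Conversely, let $(x,l)$ be accepted. Then $|F'(x)|\ge2^{-l-1}$ and $|F(x)|\le2^{1-2l-K\tau}$. On $\Delta(x,2^{-l-8\tau})$ we have $|F'-F'(x)|\le|F'(x)|/2$, so $F$ is injective there. By Rouch\'e's theorem, $F$ has a root $z$ within $2^{4-l-K\tau}$ of $x$. Comparing $F'(z)$ with $f_1$, and using $|z|^n\le8$, we find $|l-\lambda(z)|\le5$.

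We do the same for $F^*$, and replace each accepted $x$ by an approximation of $1/x$. Since $2^{-\tau-1}\le|x|\le2$, inversion increases the error by a factor of at most $2^{O(\tau)}$. It decreases the lower bound on the distance to the other roots by at most a constant factor. Altogether, every root of $F$ is now represented by at least one pair, and every pair $(x,l)$ represents a root $z$ with
\begin{equation}\label{eq:pair}
|x-z|\le2^{-l-K\tau/2},\qquad|l-\lambda(z)|\le5,\qquad|z-z'|\ge2^{-l-9\tau}\ \text{ for all roots }z'\ne z.
\end{equation}

To remove duplicates, each pair $(x,l)$ issues the $O(1)$ keys $(j,a)$ with
\[
l\le j\le l+10,\qquad a\in2^{-j-10\tau}\GI,\qquad|a-x|\le2^{-j-10\tau}.
\]
Two pairs that share a key represent the same root, by \eqref{eq:pair}. Two pairs that represent the same root $z$ share a key: take for $j$ the larger of their values $l$, and for $a$ a grid point nearest to $z$. We sort the keys and delete every pair that shares a key with an earlier pair. Exactly one pair remains for each root.

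For each remaining pair, \Iso\ returns $\Delta(x,2^{-l-10\tau})$, with the center rounded to $l+11\tau$ binary places. By \eqref{eq:pair}, each disk contains its root, and the disks are disjoint. If a disk meets the real axis, then $|z-\bar z|<2^{-l-9\tau}$, so its root is real. The converse is clear. By Lemma~\ref{lem:budget}, the disks take $O(N)$ bits in total.

\section{Complexity Analysis}\label{sec:analysis}

We first bound the total weight of the nodes of a level. The bounds on size and depth then follow from Sections~\ref{sec:eval} and~\ref{sec:split}.

\subsection{Total Weight of a Level}

\begin{lemma}\label{lem:children}
Let $\Delta(c,r)$ be a live node of level $L$, and let $\beta$ be the number of roots $z\in\Delta(c,3r)$ of $F$ with $\lambda(z)\ge KL/(5\ell)$. Then the children of the node have total weight $O(\beta\ell\log N)$.
\end{lemma}
\begin{proof}
Call $y_i$ \emph{used} if it lies in a disk $\Delta(a,2^{1-R_d})$ that defines a child. Such a child has weight at most $KL/R_d\le2d\ell$, and its defining disk contains $d$ used points. For each $d$, a point lies in $O(1)$ of these disks. It is therefore enough to show that at most $\beta$ of the $y_i$ are used.

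A used $y_i$ has modulus less than $7/4$, and for some $d$ there are $d-1$ further points $y_j$ within $2^{2-R_d}$ of it. Since $k\le12L$,
\begin{equation}\label{eq:used}
|h'(y_i)|=|E(y_i)\tilde W'(y_i)|\le2^{O(L)-(d-1)R_d}\le2^{-KL/(3\ell)}.
\end{equation}
Choose $t\in[7/4,2]$ at distance at least $1/(8k+8)$ from all the moduli $|y_i|$. On the circle $|x|=t$ we have $|h|\ge2^{-O(L\log N)}>2^{1-B}$. By \eqref{eq:close}, $g$ and $h$ have equally many zeros inside this circle.

Consider a zero $\zeta$ of $g$ inside the circle with $|g'(\zeta)|\ge2^{-KL/(4\ell)}$. Lemma~\ref{lem:simple} assigns to it a point $y_i$, which also lies inside the circle. By \eqref{eq:used}, this point is not used, and distinct zeros receive distinct points. So the number of used points is at most the number of zeros $\zeta$ inside the circle with $|g'(\zeta)|<2^{-KL/(4\ell)}$. For each of these, the root $z=c+r\zeta$ satisfies $|F'(z)|=|g'(\zeta)|/r\le2^{-KL/(5\ell)}$, because $r\ge2^{-L}$.
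\end{proof}

\begin{theorem}\label{thm:weight}
The nodes processed at level $L$ have total weight at most $K^3N/L$.
\end{theorem}
\begin{proof}
At the first level, the total weight is $O((1+n/L)\min(n,L))=O(n)=O(KN/L)$. Now consider the level $L'=KL$ that follows a level $L$. By Lemma~\ref{lem:cells}, it receives $O(N/L^2)$ cells. Their total weight is $O(NL'/L^2)=O(K^2N/L')$.

To bound the children, let $\Omega_L$ be the largest number of nodes of level $L$ whose enlarged disks $\Delta(c,3r)$ have a common point. The enlarged disk of a child lies in that of its parent. For each parent and each $d$, a point lies in $O(1)$ enlarged children. Together with Lemma~\ref{lem:cells}(a), this gives $\Omega_{KL}=O(1+\Omega_L\log N)$. As there are $O(1)$ levels, $\Omega_L\le(\log N)^{O(1)}$ at all of them.

By Lemma~\ref{lem:budget}, at most $15\ell N/L'$ roots satisfy $\lambda(z)\ge L'/(5\ell)$. By Lemma~\ref{lem:children}, the children have total weight $(\log N)^{O(1)}N/L'\le KN/L'$.
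\end{proof}

The exponent of $K$ in this bound does not grow from level to level, because the weight is charged afresh to the roots of $F$ each time.

\subsection{Size and Depth}

\begin{theorem}
\Iso\ can be implemented by a circuit of size $K^{O(1)}N$ and depth $O(\log n\cdot\log N)$, which can be constructed in time $K^{O(1)}N$.
\end{theorem}
\begin{proof}
Consider one level. The number $q$ of interpolation points of a node is $O(K^2)$ times its weight. By Theorem~\ref{thm:weight}, the sum of all $q$ is at most $M=\lceil K^6N/L\rceil$, and $MB\le K^{O(1)}N$. For each possible value of $q$, which is a power of two with $q\le2n$, we provide $\lfloor M/q\rfloor$ copies of the circuit that processes a node. The nodes are routed to these copies by sorting.

By Theorem~\ref{thm:eval} and Lemma~\ref{lem:tools}(b), all models are computed in one step of volume $N+MB$. By Lemma~\ref{lem:split} and Theorem~\ref{thm:factor}, the points $y_i$ of a node are found in $O(\log n)$ steps of volume $qB$. To form the children, each $y_i$ lists its $O(1)$ nearby grid points $a$ for each $d$. Sorting reveals the points that are listed at least $d$ times. The acceptance test is another application of Theorem~\ref{thm:eval}. So a level takes $O(\log n)$ steps of volume $N$, and there are $O(1)$ levels.

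It remains to remove the duplicates. We sort the keys $(j,a)$ separately for each dyadic range $[b,2b)$ of $j+\tau$. Keys in this range have $O(b)$ bits. They come only from levels with $B=\Omega(b)$, which have $K^{O(1)}N/b$ candidates in total. So this is one more step of volume $N$. The disks are returned in the positions of their candidates, and unused positions are marked as empty.
\end{proof}

The exponent in $K^{O(1)}$ is absolute, and $K<2N^\eta$. Taking for $\eta$ a small enough multiple of $\eps$ proves the first theorem of the introduction.

\section{Conclusion}

The benchmark problem can be solved in log-squared parallel time with almost linear work. A bounded number of adaptive choices of precision is enough, and a massive cluster can be located by a formula in the coefficients.

Two gaps remain. The first is the factor $\log n$ in the depth, which arises only in Theorem~\ref{thm:factor}. To remove it along these lines, one would need to locate, in one step, all clusters that contain a fraction $1/K$ of the roots. The truncation argument of Theorem~\ref{thm:center} is limited to clusters that contain more than half of them. The second gap is the factor $(n\tau)^\eps$ in the size. Here the main obstacle is evaluation. We do not know how to compute $n\tau$ bits of $F(x)$, at an arbitrary point of the unit circle, with $\tilde O(n\tau)$ bit operations, even sequentially.

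\appendix
\section{Appendix: Proof of Lemma~\ref{lem:tools}}

Two $S$-bit integers can be multiplied in size $\tilde O(S)$ and depth $O(\log S)$~\cite{SS}. By Kronecker substitution, the product of two polynomials is therefore a step. Roots of unity, factorials and their reciprocals depend only on the size parameters. They are computed in softly linear time when the circuit is constructed.

\smallskip
(a) Columnsort~\cite{Lei} sorts $m$ records with a fixed number of layers of sorters for $O(m^{2/3})$ records. After $O(1)$ recursive applications, the sorters have at most $K$ inputs, and they are built by comparing all pairs. Sums are computed by a tree of carry-save adders. To answer queries, sort them together with the table entries by address, placing each entry before its queries. A parallel prefix circuit copies each entry to the queries that follow it, and a second sort restores the order.

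\smallskip
(b) The identity $2jk=j^2+k^2-(j-k)^2$ turns the transform into one polynomial product, preceded and followed by multiplications by constants. A precision of $O(b+\log m)$ bits suffices.

\smallskip
(c) By Kronecker substitution, it is enough to multiply $K$ integers with $K^{O(1)}mb$ bits. Regard each as the value at $2$ of the polynomial formed from its bits. The product of these polynomials has coefficients with $O(K\log N)$ bits. We obtain it by Fourier transforms at precision $O(K\log N)$, pointwise products of $K$ short numbers, an inverse transform and rounding. Its value at $2$ is a sum of $O(K\log N)$ long integers.

\smallskip
(d) Each power $c^j$ or $r^j$ with $j\le m$ has $O(b)$ bits. Using the digits of $j$ in base $K$, it is obtained from $O(1)$ products of at most $K$ numbers. If $P=\sum_ja_jx^j$, the coefficient of $x^l$ in $P(c+rx)$ is
\[
\frac{r^l}{l!}\sum_{j\ge l}(j!\,a_j)\,\frac{c^{j-l}}{(j-l)!}.
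\]
These sums form one convolution. We compute with $O(b+m\log m)$ bits and round to the exact result.

\smallskip
(e) The norm $\|\cdot\|$ is submultiplicative modulo $t^{m+1}$. To invert $v$ with $\|v-1\|\le1/2$, start from $w=1$ and repeatedly replace $w$ by $w\sum_{j<K}(1-vw)^j$. This raises the residual $1-vw$ to the $K$-th power, so $O(1)$ repetitions suffice. A nonzero number $a$ is inverted by applying this to $|a|^2$, scaled by a power of two. If $v(0)=1$, we also obtain the natural logarithm $\ln v=\int v'/v$.

To compute $\exp u$, start from $v=1$ and repeatedly replace $v$ by $v\sum_{j<K}\chi^j/j!$, where $\chi=u-\ln v$. The new value of $\chi$ has norm at most $\|\chi\|^K$, and $v=\exp(u-\chi)$ stays within $1/2$ of $1$. Again $O(1)$ repetitions suffice.

In both iterations we round after each repetition, keeping the constant term of a power series equal to $1$. A rounding error changes the next residual by at most $N^{O(1)}$ times its size. So a fixed precision of $b+O(\log N)$ bits is enough. \qed

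\end{document}
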